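\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{times}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\JJbar}{\overline{\mathbf{P}}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\Wnil}{W_{\mathrm{nil}}}
\newcommand{\Wtn}{W_{\mathrm{tn}}}
\newcommand{\Hilbert}[1]{#1^{[\star]}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Fl}{Fl}
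\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\title[Hilbert schemes and the link at infinity]{The Hilbert schemes of asymptotic plane curves\\ and the HOMFLY polynomial of the link at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complex affine plane curve meets a large three-sphere in its link at infinity, which in general is not the link of any singularity. We express the HOMFLY polynomial of this link, for every reduced curve, through Euler characteristics of Hilbert schemes of points. If the branches of the curve diverge from one another, the answer is the integral of Oblomkov and Shende, taken over all curves which stay at bounded distance from the given one. In general one rescales a coordinate and imposes a semisimplicity condition along finitely many lines. The formula also covers torus links of either sign, mirror images of algebraic links, and colorings by symmetric powers. We deduce it from Maulik's theorem on singularities by proving a reciprocity law over finite fields.
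\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be an algebraic curve in $\CC^2$, in coordinates for which its equation $f$ is monic of degree $n$ in $y$. The union $\Hilbert{C}$ of its Hilbert schemes of points is the space of ideals $I\subset \CC[x,y]/(f)$ of finite colength $l(I)$. The number of generators at the origin is $m(I)=\dim I/(x,y)I$; it vanishes if $C$ misses the origin. For a constructible function $\phi$ we put $\int \phi\, d\chi=\sum_c c\,\chi(\phi^{-1}(c))$.

We normalize the HOMFLY polynomial as in \cite{OS}:
\[
a\,\JJbar(L_-)-a^{-1}\,\JJbar(L_+)=(q-q^{-1})\,\JJbar(L_0),
\qquad \JJbar(\bigcirc)=\frac{a-a^{-1}}{q-q^{-1}} .
\]
Set $t=q^2$. For a braid $\beta$ with $n$ strands, writhe $w$ and closure $\widehat\beta$, let
\[
\tau(\beta)=(q/a)^{w-n}\,\JJbar(\widehat\beta)\ \in\ \ZZ[a^2,t^{\pm1},(1-t)^{-1}].
\]
By the skein relation, $\tau$ extends to a trace on the Hecke algebra, in which the braid generators satisfy $(T_i-1)(T_i+t)=0$. Oblomkov and Shende \cite{OS} proved the following statement for the curves $y^n=x^d$ with $\gcd(n,d)=1$ and for one singularity whose link is the $(2,13)$ cable of the trefoil. They conjectured it in general.

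\begin{theorem}[Maulik {\cite[Theorem 1.1]{M}}]\label{thm:maulik}
Suppose $f$ is reduced and $f(0,y)=y^n$. Let $\beta$ be the braid traced by its roots over a small circle $|x|=\epsilon$, and let $\Hilbert{C_0}$ be the space of subschemes supported at the origin. Then
\[
\tau(\beta)=\int_{\Hilbert{C_0}} t^{l}(1-a^2)^m\,d\chi .
\]
\end{theorem}

Here $\widehat\beta$ is the link of the singularity, and $w-n+1$ is the Milnor number. Maulik also treats colored links. The homological refinement proposed in \cite{ORS} is studied for torus knots by Kivinen \cite{K} and was disproved in general by Su \cite{Su}. Motivic formulas for related spaces of modules over a branch are given by Oblomkov \cite{O}. All these results concern algebraic links. Our purpose is to enlarge the class of links.

Over a \emph{large} circle $|x|=R$, the roots of a reduced $f$ are Puiseux series $y_1,\dots,y_n$ in descending powers of $x$. They trace a braid of writhe $w=\deg_x \operatorname{disc}_y f$, whose closure is the \emph{link at infinity} $L_\infty$ of $C$; see Neumann \cite{N}. The Hilbert schemes of $C$ alone cannot recover $\JJbar(L_\infty)$, since for smooth $C$ their Euler characteristics depend only on $\chi(C)$. We therefore let the curve move.

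\begin{theorem}\label{thm:diverge}
Suppose $|y_i-y_j|\to\infty$ as $x\to\infty$, for all $i\ne j$. Let $\mathcal C$ be the family of all curves, monic of degree $n$ in $y$, whose roots $y_i'$ can be numbered so that each $y'_i-y_i$ is bounded. Let $\Hilbert{\mathcal C}$ be its relative Hilbert scheme. Then
\[
\JJbar(L_\infty)=(a/q)^{w-n}\int_{\Hilbert{\mathcal C}} q^{2l}(1-a^2)^m\,d\chi .
\]
\end{theorem}

For $f=y^n-x^d$, a torus acts on the family and its fixed subschemes lie on $C$ at the origin. This case is thus the theorem of \cite{OS} on torus knots. For the curves $(x,y)=(u^4,u^6+u^j)$ with $j=1,3,5$ we obtain the $(2,7)$, $(2,9)$ and $(2,11)$ cables of the trefoil, none of which is algebraic.

Without its hypothesis, Theorem \ref{thm:diverge} is false. We now give the statement which holds for every curve. Let $f$ be any monic polynomial of degree $n$ over $\CC((x^{-1}))$, possibly non-reduced, and fix $r\in\RR$. Delete from the roots $y_i$ all terms which are $o(|x|^{-r})$. Let $c_1,c_2,\dots$ be the distinct series so obtained, and $n_1,n_2,\dots$ their multiplicities. The $c_i$ trace a braid over a large circle. Replace the strand $c_i$ by a cable of $n_i$ nearby translates of it, and call the result $\beta$. Let $e$ be the product of the symmetrizers of the cables, that is, the idempotent of the subalgebra generated by the crossings $T_i$ inside cables which projects onto the character $T_i\mapsto1$. Then $\tau(\beta e)$ is a normalized HOMFLY polynomial colored by symmetric powers. If $f$ is reduced and $r$ is large, then $e=1$ and $\beta$ is the braid of $f$.

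Choose a monic $\pi\in\CC[x]$ with $k\geq 0$ roots, all simple and nonzero. Let $\xX$ be the space of pairs $(g,I)$ such that
\begin{itemize}
\item $g\in\CC[x][y]$ is monic of degree $n$, with roots $y_i'$ satisfying $y_i'/\pi-y_i=o(|x|^{-r})$;
\item $I\subset\CC[x,y]/(g)$ has finite colength, and $y$ acts semisimply on $I/\pi I$.
\end{itemize}
The condition on $g$ is affine linear, as we will see in Section \ref{sec:fourier}. Put $N=\binom n2$.

\begin{theorem}\label{thm:main}
For all $f$ and $r$, and all $\pi$ with $k>nr$,
\begin{equation}\label{eq:main}
\tau(\beta e)=t^{-kN}\int_{\xX}t^{l}(1-a^2)^m\,d\chi .
\end{equation}
If $k>nr-1$, the same holds with $m$ replaced by the sum $m'$ of the numbers of generators at all points of the line $x=0$. If $k>nr-n$, Equation \eqref{eq:main} holds at $a=0$.
\end{theorem}

As $k$ is at our disposal, this computes the HOMFLY polynomial of the link at infinity of every reduced plane curve. Theorem \ref{thm:diverge} is the case where $k=0$ and $r$ is slightly negative. Taking $f=y^n-x^d$ with $d<0$ gives the negative torus links. Substituting $x^{-1}$ for $x$ in the equation of a singularity gives the mirror image of its link.

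\vspace{2mm}
\noindent{\bf Aside.} For $k=0$, the curves $g$ are spectral curves of Higgs bundles on the projective line with an irregular pole. Shende, Treumann and Zaslow \cite{STZ} interpret the $a=0$ part of Theorem \ref{thm:maulik} for torus knots as a numerical form of the $P=W$ conjecture for such Higgs bundles. Conjectures relating stable pairs on spectral curves to torus link invariants appear in \cite{DDP,CDDNP}. That circle of ideas suggests the case $k=0$, $a=0$ of Theorem \ref{thm:main}. It plays no role in the proof.

\vspace{2mm}
Put $s=x^{-1}$. Multiplying the roots of $f$ by $s^j$ with $j\gg0$ produces a singularity at $s=y=0$. Its series of ideals satisfies a linear recurrence in $j$, which we may run backwards to $j=0$, where there is no longer a singularity. Our main step, Theorem \ref{thm:reciprocity}, says that the extrapolated value counts ideals on the global curves $g$. After some examples, the argument proceeds as follows.

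\begin{itemize}
\item Over a finite field, ideals are counted by orbital integrals for pairs consisting of a matrix and a vector, a point of view found in \cite{Y,GK}. This is set up in Section \ref{sec:orbital}.
\item The recurrence comes from a homogeneity property of these integrals. In Section \ref{sec:homog} we adapt to pairs the descent method of Waldspurger and DeBacker \cite{W1,DB}. For matrices alone, Shalika germs were applied to algebraic links by Kivinen and Tsai \cite{KT}.
\item In Sections \ref{sec:fourier} and \ref{sec:poisson} we sum over $g$ by Poisson summation. The sum is a Lie algebra analogue of the one in \cite{JZ}. As in the counts of Higgs bundles in \cite{MS,Me}, only nilpotent matrices survive on the dual side.
\item Section \ref{sec:reciprocity} proves the reciprocity law. Section \ref{sec:euler} passes to Euler characteristics and applies Theorem \ref{thm:maulik}.
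\end{itemize}

\noindent{\bf Remark.} Theorem \ref{thm:maulik} is an input, and we do not reprove it. We make no claim about link homology.

\section{Lines, parabolas, and a cubic}

We check Theorem \ref{thm:main} in two small cases, and then show why $\pi$ is needed. Write $\alpha=1-a^2$ and $z=t/(1-t)^2$. The Hilbert schemes of a smooth curve $D$ have Euler characteristic series $(1-t)^{-\chi(D)}$. A node contributes $1+z$ without the weight $\alpha^m$, and $\alpha(1+\alpha z)$ with it.

\begin{example}
The link at infinity of $f=(y-x)y(y-1)$ is a connected sum of two Hopf links, so $\tau(\beta)=(1-t)\alpha(1+\alpha z)^2$. We take $r=k=0$ and use $m'$. The curves are $g=f+by+c$, and the smooth locus of each has Euler characteristic $-1$. Sorting them by the roots of $g(0,y)$, we find the following contributions, each to be multiplied by $1-t$.
\[
\begin{array}{l|l|l}
c\ne0,\ b+c\neq0 & \text{smooth} & \alpha-3\alpha^2+2\alpha^3\\
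c=0,\ b\ne0 & \text{one node} & (1+z)(\alpha^2-\alpha^3)\\
b+c=0,\ b\ne0 & \text{one node} & \alpha^2(1+\alpha z)-(1+z)\alpha^3\\
b=c=0 & \text{two nodes} & \alpha^2(1+\alpha z)(1+z)
\end{array}
\]
The last column sums to $\alpha(1+\alpha z)^2$.
\end{example}

\begin{example}
For $f=y^2-x^{-1}$ and $r=1/2$, the braid is a single negative crossing, so $\tau(\beta)=t^{-1}a^2\alpha/(1-t)$. We take $\pi=x-1$ and use $m'$. The curves are the parabolas $x=y^2+by+c$. Semisimplicity excludes the value $-4$ of $b^2-4c$. We have $m'=1$ if $b^2-4c=0$, and $m'=2$ otherwise. The right side of Equation \eqref{eq:main} is therefore $t^{-1}(\alpha-\alpha^2)/(1-t)$, as required.
\end{example}

\begin{example}
Two roots of $f=y^3+xy^2+1$ tend to zero, and $e=1$ only for $r\ge1/2$. If we then take $k=0$, every $g$ has the form $xy^2+u(y)$ with $u(0)=1$. Such a curve is isomorphic to $\CC^*$, so the integral does not depend on $t$. But $\JJbar$ has a pole at $t=1$ for every link.
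\end{example}

\noindent{\bf Remark.} None of the three inequalities in Theorem \ref{thm:main} can be made weak, whatever the value of $k$. For $f=y-1/\pi$ and $r=k$, the only curve is $y=1$, which misses the origin. For $f=y-1/(x\pi)$ and $r=k+1$, there is no curve.

\section{Ideals and orbital integrals}\label{sec:orbital}

Until Section \ref{sec:euler} we work over a finite field $\kappa$ with $Q$ elements and characteristic greater than $n$. Put $K=\kappa((s))$, $\oO=\kappa[[s]]$ and $t'=1/(Qt)$. The group $G=\GL_n(K)$ acts on
\[
W=\Mat_n(K)\times K^n \quad\text{by}\quad \gamma(\theta,v)=(\gamma\theta\gamma^{-1},\gamma v).
\]
Let $\deg\gamma=-\val\det\gamma$, and give $\GL_n(\oO)$ volume one. For locally closed $\Omega\subset W$, let $S(\Omega)$ be the space of locally constant, compactly supported functions $\Omega\to\CC(t)$. Linear constructions are made for complex valued functions and extended over $\CC(t)$. We write
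\[
(\gamma\phi)(w)=\phi(\gamma^{-1}w),\qquad (\sigma\phi)(\theta,v)=\phi(s\theta,v).
\]

Let $\pP$ be the set of monic polynomials of degree $n$ over $K$, with the additive measure giving the integral ones volume one. For $p\in\pP$ let $w_p\in W$ be the pair $(y,1)$ on $K[y]/(p)$, in the basis $1,\dots,y^{n-1}$. A pair is \emph{cyclic} if the matrix $(v,\theta v,\dots,\theta^{n-1}v)$ is invertible. It is then uniquely of the form $\gamma^{-1}w_p$, and $\gamma^{-1}$ is this matrix. Define
\[
\Orb_p(\phi;t)=\int_G\phi(\gamma^{-1}w_p)\,t^{\deg\gamma}\,d\gamma .
\]
This is a Laurent series, because $\gamma^{-1}$ is bounded on the support of the integrand. Let $p_j$ be the polynomial whose roots are those of $p$ multiplied by $s^j$. Changing variables gives
\begin{equation}\label{eq:scale}
\Orb_p(\gamma\phi;t)=t^{-\deg\gamma}\Orb_p(\phi;t),\qquad
\Orb_p(\sigma^j\phi;t)=t^{-jN}\Orb_{p_j}(\phi;t).
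\end{equation}

For a conjugation invariant function $\omega$ on $\Mat_n(\kappa)$, let $\phi_\omega(\theta,v)=\omega(\theta\bmod s)$ on the integral pairs $W(\oO)$, and zero elsewhere. If $p$ is integral and $R=\oO[y]/(p)$, then $\Orb_p(\phi_\omega;t)$ is a sum over the $y$-stable lattices $\Lambda\supset R$. Since $\Hom_\oO(R,\oO)\cong R$, duality identifies these with the ideals of finite colength. A matrix is conjugate to its transpose, so
\begin{equation}\label{eq:ideals}
\Orb_p(\phi_\omega;t)=\sum_{I\subset R}t^{l(I)}\omega(I/sI),
\end{equation}
where $\omega$ is evaluated on the action of $y$.

We use the symmetric functions $\sm_\nu,\sh_\nu,\se_\nu,\spp_\nu$ and the scalar product of \cite{Mac}. Let $\Fl_\nu(\theta)$ be the number of $\theta$-stable flags in $\kappa^n$ with successive quotients of dimensions $\nu_1,\nu_2,\dots$. It does not depend on the order of the $\nu_i$, as the Hall algebra is commutative. Put
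\[
H=\sum_{\nu\vdash n}\Fl_\nu\,\sm_\nu,\qquad \St=\langle H,\se_n\rangle,\qquad Z_p(t)=\Orb_p(\phi_H;t).
\]
Thus $\langle H,\sh_\nu\rangle=\Fl_\nu$ and $\langle H,\sh_n\rangle=1$. If the characteristic polynomial of $\theta$ has distinct irreducible factors, of degrees $\mu_1,\mu_2,\dots$, then $H(\theta)=\spp_\mu$.

The following pairing is modelled on the local trace formula of \cite{W2}.

\begin{lemma}\label{lem:pairing}
Let $\psi,\phi\in S(W)$ be complex valued. For a suitable Haar measure $dw$ and for $Q^{-1}<|t|<1$, there is an equality of absolutely convergent integrals
\[
M(\psi,\phi):=\int_G t^{\deg\gamma}\int_W\psi\cdot\gamma\phi\ dw\,d\gamma
=\int_\pP\Orb_p(\psi;t')\Orb_p(\phi;t)\,dp .
\]
Suppose $\psi,\phi$ are supported in $s^{-c}W(\oO)$ and invariant under translation by $s^cW(\oO)$, with $c\geq1$. Then $M(\psi,\phi)\prod_{i=1}^n(1-t^i)(1-t'^{\,i})$ is a Laurent polynomial, with exponents bounded in terms of $n$ and $c$ alone.
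\end{lemma}

\begin{proof}
After averaging, we may assume both functions are invariant under $\GL_n(\oO)$. The first integral becomes a sum over $\gamma=\operatorname{diag}(s^{-d_i})$ with $d_1\ge\dots\ge d_n$. The volume of the double coset is $Q^{\sum_{i<j}(d_i-d_j)}$ times a factor depending only on which $d_i$ coincide. Expand $\psi$ and $\phi$ in products of functions of single coordinates. For such functions $F,F'$, the integral $\int F(z)F'(s^dz)\,dz$ is constant for $d\ge2c$ and proportional to $Q^d$ for $d\le-2c$. Here $d=d_i-d_j$ for an entry of the matrix, and $d=d_i$ for an entry of the vector.

Arrange $0,d_1,\dots,d_n$ in order, and enlarge by one a gap of size at least $2c$. If this raises the $i$ largest $d$'s, the summand is multiplied by $t^i$. If it lowers the $i$ smallest, the summand is multiplied by $t'^{\,i}$. Summing these geometric series proves the convergence and the last assertion.

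The cyclic pairs have full measure. In the coordinates $w=\delta^{-1}w_p$ we may take $dw=Q^{-\deg\delta}d\delta\,dp$, because the Jacobian is $\det\delta^{-1}$ times an invertible polynomial function of $p$. Replacing $\gamma$ by $\delta^{-1}\gamma$ gives the second integral.
\end{proof}

We regard $M$ as a bilinear form with values in $\CC(t)$.

\section{Homogeneity}\label{sec:homog}

Let $\wp$ be the number of partitions of $n$. A pair $(\theta,v)$ on a vector space $U$ is \emph{decomposable} if $U=U'\oplus U''$ with both summands $\theta$-stable, $v\in U'$ and $U''\ne0$. Nilpotent pairs were classified in \cite{AH,T}; for the indecomposable ones see \cite{BB}. We prove what we need.

\begin{lemma}\label{lem:pairs}
Let $U$ have dimension $n$ over a field, let $\theta\in\End U$ be nilpotent, and let $v\in U$.
\begin{enumerate}
\item Suppose $U$ is graded by an abelian group $\Gamma$, with $\theta$ homogeneous and $v$ of degree $0$. There is a compatible $\ZZ$-grading, by ``weight'', for which $\theta$ has weight $1$ and $v$ has weight $0$, with the following property. If $(\theta',v')$ has the same $\Gamma$-degrees, $\theta'-\theta$ has weights $>1$, and $v'-v$ has weights $>0$, then $(\theta',v')$ is conjugate to $(\theta,v)$ by a $\Gamma$-graded automorphism.
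\item Nilpotent pairs on $U$ form finitely many conjugacy classes. At most $\wp$ of these are indecomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $U$ into homogeneous Jordan chains $U_i$ of lengths $\lambda_1\ge\lambda_2\ge\cdots$. Let $Z\subset\End U$ be the centralizer of $\theta$. As $Z$ contains the projections, $Zv=\bigoplus\theta^{\nu_i}U_i$ with $0\le\nu_i\le\lambda_i$. Put $\mu_i=\lambda_i-\nu_i$. The natural surjection $U_i\to U_{i+1}$ and injection $U_{i+1}\to U_i$ preserve $Zv$, so $\nu_i\ge\nu_{i+1}$ and $\mu_i\ge\mu_{i+1}$. Give the chain $U_i$ the weights $-\nu_i,\dots,\mu_i-1$, and indicate weights by superscripts. Then $Zv=U^{\ge0}$.

A nonzero map $U_i\to U_{i'}$ of weight $j$ commuting with $\theta$ has $j\ge\nu_i-\nu_{i'}$ and $j\ge\mu_{i'}-\mu_i$. Hence $Z$ has no negative weights. If $v_0$ is the weight zero part of $v$, it follows that $Z^0v_0=U^0$, and then $Z^jv_0=\theta^jU^0=U^j$ for $j\ge0$. In particular $v=(1+z)v_0$ for some $z\in Z^{>0}$ of $\Gamma$-degree zero. Transporting the grading by $1+z$, we may assume $v=v_0$.

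For $j\ge0$, the map $[\,\cdot\,,\theta]:\End^j\to\End^{j+1}$ is onto, since the kernel of its transpose under the trace form is $Z^{-j-1}=0$. Together with $Z^jv=U^j$, this shows that
\[
\End^j\to\End^{j+1}\oplus\, U^j,\qquad z\mapsto([z,\theta],zv)
\]
is onto. Applying automorphisms $1+z$, with $z$ of $\Gamma$-degree zero and weight $j=1,2,\dots$ in turn, removes the difference between $(\theta',v')$ and $(\theta,v)$. This proves (1).

After rescaling the chains, $v$ is the sum of the weight zero basis vectors of some of them. So there are finitely many classes. If the pair is indecomposable, every chain contributes, and so all $\mu_i\ge1$. If $\nu_i=\nu_{i+1}$ or $\mu_i=\mu_{i+1}$, the surjection or injection above takes one of the two weight zero vectors to the other. Subtracting it from the identity gives an automorphism which removes a component of $v$. Thus $\mu$ and $\nu$ are strictly decreasing. They determine the pair, and $(\mu_i-1\mid\nu_i)$ are the Frobenius coordinates of a partition of $n$.
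\end{proof}

Let $\Wnil\subset\Wtn\subset W$ be the sets where $\theta$ is nilpotent, respectively has all eigenvalues of positive valuation. The second is open and closed. For $G$-stable $\Omega$, let $S(\Omega)_t$ be the quotient of $S(\Omega)$ by the span of all $\gamma\phi-t^{-\deg\gamma}\phi$. The \emph{class} of a compact open set is the image of its indicator function. Put
\[
\nN=S(\Wnil)_t .
\]

\begin{lemma}\label{lem:nil}
We have $\dim\nN\le\wp$. Each eigenvalue of $\sigma$ on $\nN$ is a power of $t$ times a power of $\operatorname{char}\kappa$.
\end{lemma}

\begin{proof}
There are finitely many orbits in $\Wnil$. By \cite[\S1]{BZ} they are locally closed and the orbit maps are open. The weight grading of a nilpotent pair $w=(\theta,v)$ supplies $\delta\in G$ with $\delta w=(s^{-1}\theta,v)$. So $\nN$ has a $\sigma$-stable filtration whose pieces are quotients of the spaces $S(Gw)_t$.

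Let $J$ run over the open subgroups conjugate into $1+s\Mat_n(\oO)$. Their indices in one another are powers of $\operatorname{char}\kappa$. Splitting $Jw$ into orbits of a small normal subgroup shows that the classes $[Jw]$ all agree up to such powers. Also
\[
[J\gamma w]=t^{-\deg\gamma}[\gamma^{-1}J\gamma\, w] .
\]
Thus $[Jw]$ spans $S(Gw)_t$, and the case $\gamma=\delta$ gives the eigenvalue of $\sigma$. If $w$ is decomposable, it is fixed by some $\gamma$ of nonzero degree, which forces $[Jw]=0$.
\end{proof}

A basis $b_i$ of $V=K^n$ and real numbers $u_i$ define a filtration
\[
V_{\ge u}=\Big\{\sum z_ib_i : \val z_i+u_i\ge u\Big\},
\]
and hence a filtration of $\End V$. A \emph{coset of depth $\rho$} is a set
\[
(\theta+\End_{>\rho})\times(v+V_{>0}),\qquad \theta\in\End_{\ge\rho},\ v\in V_{\ge0},
\]
for some such filtration. Identify $V_{\ge u}/V_{>u}$ with $V_{\ge u+1}/V_{>u+1}$ using $s$, and let $U$ be the sum of these spaces over $u\in\RR/\ZZ$. A coset is then the same as a pair $(\bar\theta,\bar v)$ on $U$ of degrees $\rho$ and $0$. If $\bar\theta$ is not nilpotent, every matrix in the coset has an eigenvalue of valuation $\rho$.

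Call the cosets of $sW(\oO)$ in $W(\oO)$ \emph{standard}. Let $\eE\subset S(\Wtn)_t$ be spanned by the classes of the standard cosets with $\bar\theta$ nilpotent.

\begin{lemma}\label{lem:dimE}
We have $\dim\eE\le\wp$.
\end{lemma}

\begin{proof}
View pairs as representations of the quiver with a loop and an incoming arrow. Let $(\bar\theta,\bar v)$ be decomposable, with $\kappa^n=U'\oplus U''$. Let $D$ be the union of the standard cosets obtained by making the block $U''\to U'$ of $\bar\theta$ arbitrary. Let $\gamma$ act by $1$ on $U'$ and by $s^{-1}$ on $U''$. Then $\gamma D$ is the union of those obtained by making arbitrary both the block $U'\to U''$ and the $U''$-component of $\bar v$.

In each union the pairs are extensions of one summand by the other. The split ones are conjugate to $(\bar\theta,\bar v)$ under $\GL_n(\kappa)$. The middle term of a nonsplit extension has a smaller endomorphism algebra than the direct sum. Since $\deg\gamma\ne0$, the relation $[\gamma D]=t^{-\deg\gamma}[D]$ expresses the class of $(\bar\theta,\bar v)$ through pairs with smaller endomorphism algebras. By induction the indecomposable pairs span $\eE$.
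\end{proof}

\begin{lemma}\label{lem:descent}
If $D$ is a coset of depth $\rho\le0$, the class of $D\cap\Wtn$ lies in $\eE$.
\end{lemma}

\begin{proof}
Call $D$ bad otherwise. Up to the action of $G$, we may use the standard basis and take $0\le u_i<1$. A coset of depth zero is then a union of standard ones, so is not bad.

Suppose bad cosets exist, and let $\rho^*$ be the supremum of their depths. Choose a sequence of them whose parameters $(u,\rho)$ converge to some $(u^*,\rho^*)$. Near the limit, the filtrations satisfy
\[
\End^*_{>\rho^*}\subset\End_{>\rho}\subset\End_{\ge\rho}\subset\End^*_{\ge\rho^*},
\qquad V^*_{>0}\subset V_{>0}\subset V_{\ge0}\subset V^*_{\ge0}.
\]
A coset late in the sequence is therefore a finite union of cosets with parameters $(u^*,\rho^*)$. One of these, say $D$, is bad. So $\rho^*<0$, and $\bar\theta$ is nilpotent since $D$ meets $\Wtn$.

Apply Lemma \ref{lem:pairs}(1) with $\Gamma=\RR/\ZZ$. Choose a basis defining the filtration whose image in $U$ consists of vectors of pure weights $j_i$. For small $\epsilon>0$, consider the parameters $u^*_i+\epsilon j_i$ and $\rho^*+\epsilon$. The coset $D'\supset D$ with these parameters is the union of the old cosets $(\theta',v')$ described in that lemma. They are conjugate to $D$ by elements of degree zero, so $[D']$ is a positive integer multiple of $[D]$. Hence $D'$ is bad, contrary to the choice of $\rho^*$.
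\end{proof}

The map $\phi\mapsto(\sigma\phi)|_{\Wtn}$ acts on $S(\Wtn)_t$; we again call it $\sigma$. It lowers depth by one, so it preserves $\eE$. Restriction $\eE\to\nN$ commutes with $\sigma$.

\section{The Fourier transform}\label{sec:fourier}

Fix a nontrivial character of $\kappa$, and let $\xi(z)$ be its value on the constant coefficient of $z\in K$. Using the self-dual measure, we transform in the matrix variable only:
\[
\hat\phi(\eta,v)=\int\phi(\theta,v)\,\xi(\tr\theta\eta)\,d\theta .
\]
This commutes with $G$, and $\widehat{\sigma\phi}=Q^{n^2}\sigma^{-1}\hat\phi$. On combinations of standard cosets it is a multiple of the Fourier transform of $\Mat_n(\kappa)$. Define
\[
\{\phi\}=\text{the image of }\hat\phi|_{\Wnil}\text{ in }\nN .
\]
Let $S_\rho$ be the space of $\phi$ such that, on the support of $\hat\phi$, all eigenvalues of $\eta$ have valuation at least $\rho$. This condition on $\eta$ is open and closed, and $\sigma S_\rho=S_{\rho+1}$. Every element of $S(\Wnil)$ is the restriction of some $\hat\psi$ with $\psi\in S_\rho$. Therefore:
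\begin{equation}\label{eq:kernel}
\parbox{0.8\textwidth}{If $\phi\in S_\rho$ and $\{\phi\}=0$, then $\phi$ is a sum of functions $\gamma\psi-t^{-\deg\gamma}\psi$ with $\psi\in S_\rho$, and of a function in $S_\rho$ whose transform vanishes on $\Wnil$.}
\end{equation}

Let $\Gr_i(\theta)$ be the number of $i$-dimensional subspaces of $\ker\theta$. The case $i=n$ of the next lemma is due to Springer \cite{Sp}.

\begin{lemma}\label{lem:weights}
We have $\phi_1\in S_1$, $\phi_{\Fl_\nu}\in S_{1/n}$ and $\phi_{\Gr_i}\in S_0$. Moreover
\[
\{\phi_{\langle H,\se_i\sh_{n-i}\rangle}\}=Q^{i(i+1)/2}\{\phi_{\Gr_i}\},
\qquad \{\sigma\phi_{\St}\}=Q^{n(n+1)/2}\{\phi_1\}.
\]
\end{lemma}

\begin{proof}
Up to a common constant, the finite transform takes the indicator of a subspace of codimension $c$ to $Q^{-c}$ times the indicator of its annihilator. The annihilator of the stabilizer of a flag consists of the $\eta$ which \emph{lower} it, taking each step into the preceding one. Such $\eta$ are nilpotent, and the first assertions follow.

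For nilpotent $\eta$ on $U\neq0$, the $Q$-binomial theorem gives $\sum_{U_1}(-1)^{d-1}Q^{\binom d2}=1$, where $U_1$ runs over the nonzero subspaces of $\ker\eta$ and $d=\dim U_1$. Iterating, the flags in $U$ lowered by $\eta$ have total weight one, if a flag of type $\nu$ has weight $\prod_h(-1)^{\nu_h-1}Q^{\binom{\nu_h}2}$.

Now $\se_i=\sum_\nu\prod_h(-1)^{\nu_h-1}\sh_{\nu_h}$, summed over compositions of $i$. The stabilizer of a flag of type $(\nu,n-i)$ has codimension $\binom i2-\sum\binom{\nu_h}2+i(n-i)$. So at nilpotent $\eta$, the transform of $\langle H,\se_i\sh_{n-i}\rangle$ is $Q^{-\binom i2-i(n-i)}$ times the number of $i$-dimensional $U\supset\operatorname{im}\eta$. The transform of $\Gr_i$ is $Q^{-ni}$ times the same number. This proves the first formula. The second follows from the case $i=n$, since $\sigma\phi_{\Gr_n}=\phi_1$.
\end{proof}

We next encode the asymptotic condition. Fix $f\in\pP$ and $r\in\RR$. The roots of $f$ are Puiseux series, as the characteristic exceeds $n$. Define $c_i,n_i$ as in the Introduction, by deleting the terms of valuation greater than $r$. Then $f_0=\prod(y-c_i)^{n_i}$ lies in $\pP$, and $\val(c_i-c_{i'})\le r$ for $i\ne i'$. Let $\uU\subset\pP$ consist of the $p$ having $n_i$ roots in the disc $\val(z-c_i)>r$, for each $i$. Write $p=\prod p^{(i)}$ accordingly.

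Let $K'$ be the splitting field of $f_0$, and let $\val_i$ be the Gauss valuation on $K'(z)$:
\[
\val_i\sum b_h(z-c_i)^h=\min(\val b_h+hr).
\]
Then
\begin{equation}\label{eq:rouche}
p\in\uU\iff \val_i\big(p(z)-f_0(z)\big)>\val_i f_0(z)\ \text{ for all } i .
\end{equation}
One direction follows by comparing linear factors, and the other from the Newton polygon. Thus $\uU$ is a coset of an $\oO$-lattice. Equation \eqref{eq:rouche} holds equally over $\CC$, which shows that the condition on $g$ in Theorem \ref{thm:main} is affine linear.

\begin{lemma}\label{lem:ball}
There is a complex valued $\phi_\uU\in S_{-r}$, supported on cyclic pairs, such that $\Orb_p(\phi_\uU;t)$ is $1$ for $p\in\uU$ and $0$ otherwise. Its constant $c$ in Lemma \ref{lem:pairing} is bounded in terms of $n$, $r$, and the valuations of the nonzero $c_i$ and $c_i-c_{i'}$.
\end{lemma}

\begin{proof}
Identify $K^n$ with $V=K[y]/(f_0)$. Then $V\otimes K'=\bigoplus K'[y]/(y-c_i)^{n_i}$ has the basis $b_{ih}=(y-c_i)^h$, where $0\le h<n_i$. Put $\val\sum z_{ih}b_{ih}=\min(\val z_{ih}+hr)$. This is Galois invariant, and induces a valuation on endomorphisms. Let
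\[
D=\{(\theta,v)\in W:\ \val(\theta-y)>r,\ \val(v-1)>0\}.
\]
We take for $\phi_\uU$ a multiple of the indicator of $D$. The bound on $c$ holds because the two bases of $V\otimes K'$ are related by a confluent Vandermonde matrix.

Let $(\theta,v)\in D$ have characteristic polynomial $p$. Expanding in each block gives $\val_i(z-y)^{-1}\ge-r$. Hence
\[
\val_i\big(p(z)/f_0(z)-1\big)>0,\qquad \val_i\big((z-\theta)^{-1}v-(z-y)^{-1}1\big)>-r .
\]
The first inequality says $p\in\uU$. Let $\res_i$ be the sum of the residues in the $i$th disc. It is a Laurent coefficient on a thin annulus just inside the boundary, so $\val\res_iF\ge r+\val_iF$. Define $u$ by
\[
u\,b_{ih}=\res_i\,(z-c_i)^h(z-\theta)^{-1}v .
\]
It commutes with the Galois group, and is the identity when $(\theta,v)=(y,1)$. By the second inequality, $u$ lies in the group $J=\{u\in G:\val(u-1)>0\}$. Now $u\,b_{ih}$ is $(\theta-c_i)^h$ applied to the $i$th spectral component of $v$. So $u^{-1}(\theta,v)$ is the pair $w'_p$ formed by the vector $1$ and the direct sum of the companion matrices of the $p^{(i)}$, written in powers of $y-c_i$.

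Conversely $w'_p\in D$ for every $p\in\uU$. By the Chinese remainder theorem $w'_p=\delta^{-1}w_p$, where $\det\delta^{-1}$ is the product of the resultants of the $p^{(i)}$ divided by the same product for $f_0$. This is a unit. An element of $J$ taking one point of $D$ into $D$ preserves $D$. Therefore $\{\gamma:\gamma^{-1}w_p\in D\}=\delta J'$, where $J'$ is the stabilizer of $D$ in $J$. The orbital integral of the indicator of $D$ is thus $\operatorname{vol}J'$ on $\uU$, and zero elsewhere.

Finally, on the support of the transform we have $\tr\eta\zeta\in s\oO$ for all $\zeta\in\End V$ with $\val\zeta>r$. Suppose $\val\eta<-r$. Then a multiple of a matrix unit over $K'$ has $\val\zeta>r$ and $\tr\eta\zeta=1$. The degree $[K':K]$ divides $n!$, so we may average $\zeta$ over the Galois group to get a contradiction. Hence $\val\eta\ge-r$, and the same bound holds for its eigenvalues.
\end{proof}

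For each partition $\mu$ of $n$, choose a separable monic $f_\mu\in\kappa[y]$ with irreducible factors of degrees $\mu_i$. This is possible as $Q>n$. Let $\varepsilon_\mu\in S_0$ be the function $\phi_\uU$ for $f=f_\mu$ and $r=0$. It is a multiple of the indicator of a standard coset.

\section{Poisson summation}\label{sec:poisson}

Let $\pi=\prod_{j=1}^k(x-x_j)$ with distinct $x_j\in\kappa^*$, and let $A=\kappa[x,1/(x\pi)]$. At each place $o\in\Sigma=\{0,x_1,\dots,x_k,\infty\}$, identify the completion of $\kappa(x)$ with $K$ by $s=x-o$ or $s=x^{-1}$. For functions $\psi_o\in S(W)$, define
\[
T(\psi_0,\dots,\psi_\infty)=\sum_{p}\ \sum_{I\subset A[y]/(p)}t^{l(I)}\ \prod_{o\in\Sigma}\Orb_p(\psi_o;t)\ \in\ \CC((t)).
\]
Here $p$ runs over the monic polynomials of degree $n$ in $A[y]$. Only finitely many contribute, since $A$ is discrete in $K^\Sigma$.

\begin{proposition}\label{prop:poisson}
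Fix real numbers $\rho_o$ with $\sum\rho_o>k$, and consider functions $\psi_o\in S_{\rho_o}$. Suppose one of them is supported on cyclic pairs. Then $T$ depends on each of the others only through $\{\psi_o\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:scale} and \eqref{eq:kernel}, it suffices to show $T=0$ when some $\hat\psi_o$ vanishes on $\Wnil$. We may assume the functions are complex valued. For $\gamma\in G^\Sigma$ put
\[
\Theta(\gamma)=\sum_{w\in W(A)}\prod_o\psi_o(\gamma_o^{-1}w),\qquad \deg\gamma=\sum_o\deg\gamma_o .
\]
Only cyclic $w$ contribute, and $\GL_n(A)$ acts freely on these. The orbit of $w=\delta^{-1}w_p$ corresponds to $p$ together with the $y$-stable lattice $\delta A^n\supset A[y]/(p)$. By the product formula, the quotient of these two lattices has dimension $-\deg\delta$. Dualizing lattices to ideals as in \eqref{eq:ideals} and unfolding, we find
\[
T=\int_{\GL_n(A)\backslash G^\Sigma}\Theta(\gamma)\,t^{\deg\gamma}\,d\gamma .
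\]
Each coefficient converges absolutely, by the same computation for the $|\psi_o|$.

The subring $A\subset K^\Sigma$ is its own annihilator for the pairing $\sum_o\res_o(zz'\,dx)$. Apply Poisson summation to the matrix variable in $\Theta(\gamma)$. We obtain a sum over $(\eta,v)\in W(A)$, in which $\hat\psi_o$ is evaluated on a conjugate of $(s\eta,v)$ at finite places and of $(-s^{-1}\eta,v)$ at infinity. In a nonzero term, the eigenvalues of $\eta$ have valuation at least $\rho_o-1$ at finite $o\in\Sigma$, and at least $\rho_\infty+1$ at infinity. These bounds add up to $\sum\rho_o-k>0$. By the product formula, every elementary symmetric function of the eigenvalues vanishes. So $\eta$ is nilpotent, and the term is zero after all. Thus $\Theta=0$.
\end{proof}

If $\psi_\infty=\varepsilon_\mu$ and the other functions are supported on $W(\oO)$, only $p=f_\mu$ contributes. The curve $f_\mu=0$ is a disjoint union of affine lines over the extensions of $\kappa$ of degrees $\mu_i$. Hence
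\begin{equation}\label{eq:lines}
T(\phi_H,\phi_1,\dots,\phi_1,\varepsilon_\mu)=z_\mu:=\prod_i\frac{\spp_{\mu_i}}{1-(Qt)^{\mu_i}} .
\end{equation}

\begin{proposition}\label{prop:iso}
Restriction $\eE\to\nN$ is an isomorphism, and both spaces have dimension $\wp$.
\end{proposition}

\begin{proof}
The $z_\mu$ are linearly independent, so the $\wp\times\wp$ matrix $T(\phi_{\Fl_\nu},\phi_1,\dots,\phi_1,\varepsilon_\mu)$ is invertible. Proposition \ref{prop:poisson} applies with $(\rho_o)=(1/n,1,\dots,1,0)$, and shows that the $\{\phi_{\Fl_\nu}\}$ are linearly independent. They come from $\eE$. Now use Lemmas \ref{lem:nil} and \ref{lem:dimE}.
\end{proof}

Let $\Pi$ be the characteristic polynomial of $\sigma$ on $\eE$. It has degree $\wp$, and its roots are described by Lemma \ref{lem:nil}. In particular $\Pi(0)\ne0$. Let $\Pi'$ be obtained from it by the automorphism $t\mapsto t'$ of $\CC(t)$.

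\section{The reciprocity law}\label{sec:reciprocity}

Let $\iota$ be the involution of symmetric functions with $\iota\spp_i=-\spp_i$. For $\phi\in S(W)$, consider
\[
M_j(\phi)=t^{-n}\,\iota M(\sigma^j\phi_H,\phi).
\]
Choose $j_0$ so that $(s^{j_0}\theta,v)\in\Wtn$ on the support of $\phi$. For $\phi=\phi_\uU$ and $j\ge j_0$, Lemmas \ref{lem:pairing} and \ref{lem:ball} show that this is an average of series of ideals of singularities:
\begin{equation}\label{eq:average}
M_j(\phi_\uU)=t^{-n}\,t'^{\,-jN}\int_\uU\iota Z_{p_j}(t')\,dp .
\end{equation}

\begin{lemma}\label{lem:extrapolate}
The sequence $M_j(\phi)$, $j\ge j_0$, satisfies the linear recurrence with characteristic polynomial $\Pi'$. Let $Y_j(\phi)$, $j\in\ZZ$, be the solution extending it. Then $Y_j(\phi)$ depends only on $\{\phi\}$, and $Y_0(\varepsilon_\mu)=z_\mu$. In particular, the $\{\varepsilon_\mu\}$ form a basis of $\nN$.
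\end{lemma}

\begin{proof}
Up to a factor independent of $j$, we have $M(\sigma^j\phi_H,\phi)=M(\sigma^{j-j_0}\phi_H,\sigma^{-j_0}\phi)$. The function $\sigma^{-j_0}\phi$ is supported on $\Wtn$, so pairing with it factors through $S(\Wtn)_{t'}$. There $\Pi'(\sigma)$ annihilates the coefficients of $\phi_H$. This gives the recurrence.

As $\phi_H$ is even in $\theta$, Fourier inversion gives
\begin{equation}\label{eq:plancherel}
M(\sigma^j\phi_H,\phi)=M(\hat\phi_H,\sigma^j\hat\phi).
\end{equation}
Since $\hat\phi_H$ is supported on $\Wtn$, the right side depends only on the image of $\sigma^j\hat\phi|_{\Wtn}$ in $S(\Wtn)_t$. Suppose $\hat\phi$ vanishes on $\Wnil$. The characteristic polynomials occurring on its support then avoid a neighborhood of $y^n$, so $\sigma^j\hat\phi$ vanishes on $\Wtn$ for large $j$. Hence $Y_j(\phi)=0$ for large $j$, and so for all $j$. By \eqref{eq:kernel}, $Y_j$ factors through $\nN$.

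The transform of $\varepsilon_\mu$ is a combination of standard cosets. By \eqref{eq:plancherel}, the sequence $M_j(\varepsilon_\mu)$ satisfies the recurrence $\Pi$ for all $j\ge0$. Its difference from $Y_j(\varepsilon_\mu)$ satisfies the recurrence $\Pi\Pi'$, which has nonzero constant term, and vanishes for large $j$. So $Y_0(\varepsilon_\mu)=M_0(\varepsilon_\mu)$. The $p\equiv f_\mu\bmod s$ form a set of volume $Q^{-n}$. For each of them, $\oO[y]/(p)$ is a product of unramified discrete valuation rings. Therefore
\[
M_0(\varepsilon_\mu)=(Qt)^{-n}\prod_i\frac{-\spp_{\mu_i}}{1-t'^{\,\mu_i}}=z_\mu. \qedhere
\]
\end{proof}

We turn to the global count. Let $g$ run over the polynomials in $\kappa[x][y]$ with $\pi^{-n}g(x,\pi y)\in\uU$. For a weight $\omega$ invariant under scaling, put
\[
Z(\omega)=Q^{-kn(n+1)/2}\,t^{-kN}\sum_g\ \sum_{I\subset\kappa[x,y]/(g)}t^{l(I)}\,\omega(I/xI)\prod_{j=1}^k\St\big(I/(x-x_j)I\big).
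\]

\begin{theorem}\label{thm:reciprocity}
Let $Y=Y_0(\phi_\uU)$ be the extrapolation to $j=0$ of the local series \eqref{eq:average}. Then
\[
\begin{aligned}
Q^{i(i+1)/2}Z(\Gr_i)&=\langle Y,\se_i\sh_{n-i}\rangle &&\text{if } k>nr,\\
Z(H)&=Y &&\text{if } k>nr-1,\\
Z(1)&=\langle Y,\sh_n\rangle &&\text{if } k>nr-n .
\end{aligned}
\]
\end{theorem}

\begin{proof}
Let $\psi=Q^{-n(n+1)/2}\sigma\phi_{\St}$. By Lemma \ref{lem:weights}, $\psi\in S_{1+1/n}$ and $\{\psi\}=\{\phi_1\}$. Abbreviate $T(\psi_0,\psi,\dots,\psi,\psi_\infty)$ to $T'(\psi_0,\psi_\infty)$. The polynomial $\pi$ is a uniformizer at each $x_j$ and a unit at the other finite places. So Equations \eqref{eq:scale} and \eqref{eq:ideals} give
\[
Z(\omega)=T'(\phi_\omega,\phi_\uU).
\]
Proposition \ref{prop:poisson} applies to $T'$ whenever $\rho_0+\rho_\infty+k/n>0$.

For the second formula take $\omega=\Fl_\nu$ and $\rho_0=1/n$. For the third take $\nu=(n)$ and $\rho_0=1$. In both cases $\rho_\infty=\min(-r,0)$ satisfies the inequality. By Lemma \ref{lem:extrapolate}, there is a combination $\phi'=\sum b_\mu\varepsilon_\mu$ with $\{\phi'\}=\{\phi_\uU\}$. Since $\sigma$ is invertible on $\nN$, there is also a combination $\phi''$ of the $\sigma\varepsilon_\mu\in S_1$ with $\{\phi''\}=\{\phi_\omega\}$. The functions $\phi_\uU,\phi',\phi''$ are all supported on cyclic pairs. We may therefore change one argument at a time:
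\[
T'(\phi_\omega,\phi_\uU)=T'(\phi'',\phi_\uU)=T'(\phi'',\phi')=T'(\phi_\omega,\phi').
\]
Next apply Proposition \ref{prop:poisson} with $(\rho_o)=(\rho_0,1,\dots,1,0)$ to replace each $\psi$ by $\phi_1$. By Equation \eqref{eq:lines}, the result is $\langle\sum b_\mu z_\mu,\sh_\nu\rangle$. By Lemma \ref{lem:extrapolate}, $\sum b_\mu z_\mu=Y$.

If $k>nr$, we may take $\rho_0=0$ and $\rho_\infty=-r$. Lemma \ref{lem:weights} then reduces the first formula to the second.
\end{proof}

\section{Passage to Euler characteristics}\label{sec:euler}

We return to the complex data $f,r,\pi$ of Theorem \ref{thm:main}. For a symmetric function $F$ of degree $n$, let $F[1-a^2]$ be its value at $\spp_i=1-a^{2i}$. Then
\begin{equation}\label{eq:plethysm}
F[1-a^2]=\sum_i(-a^2)^i\langle F,\se_i\sh_{n-i}\rangle,\qquad (\iota F)[1-a^2]=a^{2n}F[1-a^{-2}].
\end{equation}

Define $H$, $\St$ and $\Gr_i$ for a complex matrix by taking Euler characteristics in place of numbers of points. Let $\lambda$ list the sizes of all its Jordan blocks. A stable flag fixed by the torus scaling the blocks is a sum of flags in the blocks, and a block has exactly one stable flag of each type. So $H=\sh_\lambda$. It follows that $\St$ is $1$ on semisimple matrices and $0$ on the others, and that
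\begin{equation}\label{eq:weights}
H(I/xI)[1-a^2]=(1-a^2)^{m'},\qquad \sum_i(-a^2)^i\Gr_i(I/xI)=(1-a^2)^m .
\end{equation}

Over $\CC$ or $\kappa$, we give $\uU$ coordinates by writing
\[
p^{(i)}=(y-c_i)^{n_i}+\sum_{h\geq1} z_{ih}(y-c_i)^{n_i-h},\qquad \val z_{ih}>hr .
\]
For one $i$ in each Galois orbit, the $z_{ih}$ are arbitrary such series in the field of definition of $c_i$. Their coefficients are the coordinates. Fix $j_0\geq0$ with $r>-j_0$ and all $\val c_i>-j_0$. For $j\ge j_0$, let $E(p_j)$ be the integral of Theorem \ref{thm:maulik} for the germ $p_j(s,y)=0$. Its coefficient of $t^l$ depends only on $p_j\bmod s^{l+1}$, hence on finitely many coordinates. We integrate it over $\uU$ by using any large enough finite set of them. Let $\Delta^2$ be the full twist on $n$ strands.

\begin{lemma}\label{lem:local}
For $j\ge j_0$, we have $\int_\uU E(p_j)\,d\chi=\tau(\Delta^{2j}\beta^{-1}e)$.
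\end{lemma}

\begin{proof}
Let $u\in\CC^*$ act by $z_{ih}\mapsto u^hz_{ih}$. This multiplies by $u$ the deviation of each root from its $c_i$. We claim that each coefficient of $E(p_j)$ is invariant. By changing coordinates of high order, we may assume $p_j$ is a reduced polynomial. A path from $1$ to $u$ then gives an isotopy of the braids over a small circle, and the claim follows from Theorem \ref{thm:maulik}. So the integral equals the value at the only fixed point, $p=f_0$.

We evaluate this by an infinite twist, in the manner of \cite{R}. The polynomials with roots $s^j(c_i+hs^d)$, $1\le h\le n_i$, converge to $(f_0)_j$ as $d\to\infty$. A small circle in $s$ is a large circle in $x$ traversed backwards. Their braids are thus $\Delta^{2j}\beta^{-1}\Delta_c^{2d}$, where $\Delta_c^2$ is the product of the full twists of the cables. A full twist acts on each irreducible representation of the Hecke algebra by a power of $t$, whose exponent is positive except on the trivial representation, where it is zero \cite[\S9]{J}. So $\Delta_c^{2d}\to e$ in the $t$-adic topology, and Theorem \ref{thm:maulik} completes the proof.
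\end{proof}

The following fact is standard.

\begin{lemma}\label{lem:congruence}
Let $X_i$ be finitely many separated schemes of finite type over a finitely generated ring $R\subset\CC$, and let $\ell$ be a prime. There is a homomorphism from $R$ to a finite field $\kappa$ such that $Q\equiv1$ and $\#X_i(\kappa)\equiv\chi(X_i(\CC))$ modulo $\ell$.
\end{lemma}

\begin{proof}
Over a nonempty open subset of $\operatorname{Spec}R[1/\ell]$, the compactly supported cohomology sheaves with coefficients in $\FF_\ell$ are locally constant. Choose a closed point there. Extend its residue field until $Q\equiv1$ and Frobenius acts trivially on the stalks. Now apply the trace formula modulo $\ell$ \cite{D}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $P_j=t^{jN}\tau(\beta\Delta^{-2j}e)$. This sequence satisfies a recurrence of order $\wp$ whose characteristic roots are powers of $t$. Consider the anti-automorphism of the Hecke algebra which inverts both braids and $t$. It fixes $e$. Taking the mirror image of a link inverts $a$ and $q$ in $\JJbar$. Therefore
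\begin{equation}\label{eq:mirror}
P_j=(a^2/t)^n\,t^{jN}\cdot\tau(\Delta^{2j}\beta^{-1}e)\big|_{a\to a^{-1},\ t\to t^{-1}} .
\end{equation}

Let $R\subset\CC$ be a finitely generated ring containing the coefficients of the $c_i$, the roots of $\pi$, and the $n!$-th roots of unity. Invert in it $n!$, the roots of $\pi$ and their differences, and the leading coefficients of the nonzero $c_i$ and $c_i-c_{i'}$. Every homomorphism $R\to\kappa$ then yields data as in Section \ref{sec:reciprocity}. The coordinates on $\uU$ and the linear equations \eqref{eq:rouche} for $g$ are defined over $R$ and commute with specialization. So do the spaces of ideals of given colength, with the flags or subspaces counted by our weights.

Fix a prime $\ell$, and one coefficient in $t$ of the identity to be proved. Let $B$ be the localization of $\ZZ[t]$ at $(\ell)$, with residue field $\FF_\ell(t)$. We first choose $\kappa$ so that $Q\equiv 1$ and
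\begin{equation}\label{eq:congruence}
Y_j(\phi_\uU)[1-a^2]\equiv P_j \pmod{\ell B[a^2]}\qquad\text{for } j_0\le j<j_0+2\wp .
\end{equation}

The Jacobian of $(p^{(i)})\mapsto p$ is a constant times the product of the resultants, whose valuation is constant on $\uU$. Also $\operatorname{vol}\uU$ is a power of $Q$. Hence each coefficient of $\int_\uU Z_{p_j}(t')[1-a^{-2}]\,dp$ is a power of $Q$ times a sum over finitely many of our coordinates. By Lemmas \ref{lem:local} and \ref{lem:congruence}, we can make any prescribed finite set of these coefficients congruent to those of $\tau(\Delta^{2j}\beta^{-1}e)$, written in the variables $a^{-1},t'$. By Lemmas \ref{lem:pairing} and \ref{lem:ball}, the integral becomes a polynomial in $t'$ after multiplication by $\prod_i(1-t'^{\,i})(1-(Qt')^i)$, and the degree is bounded \emph{independently of $\kappa$}. So a finite set of coefficients, fixed in advance, forces the two rational functions to be congruent. Since $t'\equiv t^{-1}$, Equations \eqref{eq:average}, \eqref{eq:plethysm} and \eqref{eq:mirror} give \eqref{eq:congruence}. In applying Lemma \ref{lem:congruence}, we also include the finitely many schemes whose points are counted by the chosen coefficient of $Z(H)$ and of the $Z(\Gr_i)$.

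The roots of $\Pi'$ are units of $B$, by Lemma \ref{lem:nil}. So the difference of the two sides of \eqref{eq:congruence} satisfies a monic recurrence of order $2\wp$ over $B$, with unit constant term. The congruence therefore holds for every $j$, and in particular
\[
Y[1-a^2]\equiv\tau(\beta e).
\]

Suppose $k>nr$. By Theorem \ref{thm:reciprocity} and \eqref{eq:plethysm}, the Laurent expansion of the left side is
\[
\sum_i(-a^2)^iQ^{i(i+1)/2}Z(\Gr_i).
\]
Both expansions have $\ell$-integral coefficients. Multiplying by a common denominator which is nonzero modulo $\ell$, we see that they agree modulo $\ell$ term by term. By the choice of $\kappa$ and \eqref{eq:weights}, the chosen coefficient of the displayed sum is congruent to that of $t^{-kN}\int_\xX t^l(1-a^2)^m\,d\chi$. The two sides of \eqref{eq:main} have coefficients in $\ZZ[a^2]$, and $\ell$ was arbitrary, so they are equal. The other two assertions follow in the same way from the formulas for $Z(H)$ and $Z(1)$.
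\end{proof}

\end{document}
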